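\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\Mat}{\operatorname{Mat}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}

\title[The Hopf conjecture for cubulated manifolds]{The Hopf conjecture for cubulated negatively curved manifolds and applications.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed negatively curved manifold $M$ of dimension $2k$ satisfies the strict inequality $(-1)^k\chi(M)>0$ conjectured by Hopf, provided its fundamental group is cubulated. More generally, the inequality holds for every closed aspherical $2k$-manifold whose fundamental group embeds in a cubulated hyperbolic group. We apply this to manifolds with totally geodesic boundary, to P-manifolds, to the middle $L^2$-Betti number, and to fibrations over the circle and the torus.
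\end{abstract}

\maketitle

\section{Introduction.}

Negative curvature is expected to be visible in the simplest topological invariants of a manifold. For a closed negatively curved Riemannian manifold $M$ of dimension $2k$, two long-standing conjectures of this kind are (1) the {\it Hopf conjecture}, that $(-1)^k\chi(M)>0$, and (2) the stronger {\it Singer conjecture}, that the $L^2$-Betti number $b_i^{(2)}(\tilde M)$ is zero for $i\neq k$ and positive for $i=k$. The Hopf conjecture is known in dimensions $2$ and $4$ \cite{Ch}, for locally symmetric spaces, under pinching assumptions \cite{BK}, and for K\"ahler manifolds \cite{Gr}. Both conjectures have weak forms for aspherical manifolds, in which equality is allowed. In dimension four these were proved for right-angled Coxeter groups in \cite{DO}, and in general in the recent preprint \cite{O}. See \cite{AOS2} for recent work on Coxeter groups.

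In applications one often needs the strict inequality. For example, Lafont \cite{L} proves a co-Hopf property for spaces glued from negatively curved manifolds with totally geodesic boundary, assuming that one piece has a non-zero characteristic number. He observes that the Hopf conjecture would supply such a number. We prove the strict inequality in all even dimensions, under a hypothesis on the fundamental group alone.

\begin{Def}
A group is {\it cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.
\end{Def}

Examples include the fundamental groups of closed arithmetic hyperbolic manifolds of simplest type \cite{BHW}, of Gromov-Thurston manifolds \cite{Gi}, and of strict hyperbolizations \cite{LR}. Our main result is:

\begin{Thm}[Hopf inequality]
Let $M$ be a closed aspherical topological manifold of dimension $2k$, and assume that $\pi_1(M)$ embeds in a cubulated hyperbolic group. Then
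$$(-1)^k\chi(M)>0.$$
In particular, the Hopf conjecture holds for every closed negatively curved Riemannian manifold with cubulated fundamental group.
\end{Thm}

A simple, thick, negatively curved P-manifold in the sense of \cite{L} is a connected union of finitely many compact negatively curved $n$-manifolds with non-empty totally geodesic boundary, called chambers. Their boundary components are identified isometrically in families of at least three. We obtain the following consequences.

\begin{Cor}[Geodesic boundary]
Let $n\geq 2$. If $M$ is a compact negatively curved $n$-manifold with non-empty totally geodesic boundary and cubulated fundamental group, then $(-1)^{\lfloor n/2\rfloor}\chi(M)>0$. If $P$ is a simple, thick, negatively curved $n$-dimensional P-manifold with cubulated fundamental group, then $(-1)^{\lceil n/2\rceil}\chi(P)>0$.
\end{Cor}

\begin{Cor}[Middle $L^2$-Betti number]
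For $M$ as in Theorem 1.1, we have $b_i^{(2)}(\tilde M)\neq 0$ if and only if $i=k$.
\end{Cor}

\begin{Cor}[Fibrations]
Let $M$ be a closed aspherical manifold whose fundamental group embeds in a cubulated hyperbolic group. If $M$ is a bundle over the circle with fiber a closed manifold $F$, then $F$ has even dimension $2k$ and $(-1)^k\chi(F)>0$. Moreover, $M$ is not a bundle of closed manifolds over the $2$-torus.
\end{Cor}

The proof uses homology with coefficients in a skew field $\D_\Gamma$ of characteristic two, which contains the group ring $\F_2\Gamma$ of a bi-orderable group $\Gamma$. Its first ingredient does not involve curvature:

\begin{Thm}[Self-intersections]
Let $N$ be an aspherical $n$-manifold without boundary, not necessarily compact, with bi-orderable fundamental group $\Gamma$. Then:
\begin{enumerate}
\item $H_d(N;\D_\Gamma)=0$ for $d>n/2$.
\item If $n=2k$, every non-zero class in $H_k(N;\D_\Gamma)$ has non-zero self-intersection.
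\end{enumerate}
\end{Thm}

Theorem 1.2 is proved in Section 2. Part (1) gives the weak inequality $(-1)^k\chi(M)\geq 0$, and the main task is to exclude equality. Part (2) reduces this to finding a cycle of dimension at least $k$, in an open subset $U$ of a finite cover of $M$, which survives in the homology of the image of $\pi_1(U)$.

In Section 3 we prepare the finite cover. We arrange that the union of any two hyperplanes of the cubulation is $\pi_1$-injective, and that the abelian cover defined by all the hyperplanes has non-zero homology.

In Section 4 we construct the cycle and deduce the corollaries. A minimal family of hyperplanes with non-acyclic abelian cover gives a map to a torus $T^r$ which behaves homologically like a bundle of closed manifolds. Its fiber has homology in some degree $\geq (n-r)/2$, where $n=2k$. A product of punctured $2$-tori in $T^r$ contributes $\lfloor r/2\rfloor$ further degrees, and its preimage is the set $U$.

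\begin{Rmk}
(1) Theorem 1.1 does not settle the Hopf conjecture in general. For instance, it says nothing about fundamental groups with property (T). Hyperbolicity cannot be dropped, as is shown by a torus or by a product of two closed hyperbolic $3$-manifolds.

(2) Several ideas come from earlier work. Induction on the complexity of elements of a skew field is due to Hughes \cite{Hu} and Dicks-Herbera-S\'anchez \cite{DHS}; see also \cite{JL}. Lemma 3.3 is a version of Kielak's fibering argument \cite{K}, as extended in \cite{J}, \cite{F}, with control on the character. Claim 1 of Section 4 is a form of Milnor's duality \cite{Mi}. Theorem 1.2 was suggested by the anisotropy of face rings in characteristic two \cite{PP}, and by the examples of \cite{AOS1}, in which mod $p$ homology grows outside the middle dimension for odd $p$.
\end{Rmk}

\section{Self-intersections in characteristic two.}

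Write $\F=\F_2$; unadorned tensor products are over $\F$. Let $G$ be a group with a bi-invariant order. Such a group is locally indicable, i.e. every non-trivial finitely generated subgroup maps onto $\Z$. By a theorem of Malcev and Neumann, the formal $\F$-linear combinations of elements of $G$ with well-ordered support form a skew field. For $H\leq G$, let $\D_H$ be the skew subfield generated by $\F H$, and put $\D=\D_G$. We use three standard facts.

\begin{itemize}
\item[(D1)] Elements of $G$ in distinct cosets $Hg$ are left linearly independent over $\D_H$. This holds because the elements of $\D_H$ are supported in $H$.
\item[(D2)] Let $L$ be normal in $H$, and $R=\bigoplus_{h\in H/L}\D_Lh$. If $H/L$ is finite, then $R=\D_H$. If $H/L\cong\Z^r$, then $R$ is an Ore domain with skew field of fractions $\D_H$. Hence, for any order on the group $H/L$, the skew field $\D_H$ embeds in that of series $\sum_{h\in H/L}x_hh$, with $x_h\in\D_L$ and well-ordered support.
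\item[(D3)] The map $g\mapsto g^{-1}$ extends to an anti-automorphism $x\mapsto x^*$ of $\D$.
\end{itemize}

For (D3), Hughes' theorem \cite{Hu} implies that for a locally indicable group, a skew field generated by $\F G$ in which (D1) holds for all pairs $L\lhd H$ with $H/L\cong\Z$ is unique up to isomorphism over $\F G$. One applies this to $\D$ and its opposite.

By (D2), a homomorphism $\phi:H\to\Z$ gives every $x\in\D_H$ a Laurent expansion $x=\sum_{m\geq m_0}x^{(m)}$. We call $x^{(m)}$ the {\it component} of degree $m$.

Left multiplication makes $\D$ a local system on any space $Z$ with a homomorphism $\pi_1(Z)\to G$. The groups $H_i(Z;\D)$ and $H^i(Z;\D)$ are right $\D$-vector spaces. By (D3) the second is dual to the first, so they vanish together. If $\pi_1(Z)$ maps into $H$, then $H_*(Z;\D)=H_*(Z;\D_H)\otimes_{\D_H}\D$.

We need a way of measuring how complicated an element of $\D$ is.

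\begin{Def}
We define formal expressions recursively. A {\it monomial} is an expression $\mu=y_1^{-1}\cdots y_r^{-1}g$, where $r\geq 0$, the $y_i$ are denominators, and $g\in G$. We call $g$ its {\it end}. A {\it polynomial} is a finite sum $y=\sum\mu_j$ of monomials. A {\it denominator} is a polynomial with non-zero value in $\D$, one of whose monomials has end $1$. The {\it leaves} of an expression are the ends occurring in it at any depth. Its {\it complexity} is the ordinal defined by
$$|\mu|=\bigoplus_i\omega^{|y_i|},\qquad |y|=\bigoplus_j\omega^{|\mu_j|},$$
where $\oplus$ is the natural sum of ordinals.
\end{Def}

The complexity decreases when a denominator of a monomial, or a monomial of a polynomial, is replaced by finitely many simpler ones (possibly none). A proper subexpression is simpler than the whole.

The rule $gy^{-1}=(gyg^{-1})^{-1}g$ lets us multiply expressions by group elements without changing their complexity. It also writes a product of monomials as a monomial, whose denominators are conjugates of those of the factors. A polynomial with non-zero value becomes a denominator after right multiplication by the inverse of one of its ends, and we call this {\it normalizing} it. It follows that every element of $\D_H$ is the value of a polynomial with leaves in $H$.

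Fix $\phi:H\to\Z$ with kernel $L$. A monomial with leaves in $H$ is {\it homogeneous of degree $m$} if its denominators have all their leaves in $L$, and $\phi$ takes the value $m$ on its end.

\begin{Lem}
For expressions with leaves in $H$, we have:
\begin{enumerate}
\item If a monomial $\mu$ is not homogeneous, then each $\mu^{(m)}$ is a finite sum of homogeneous monomials of degree $m$, all simpler than $\mu$.
\item If a denominator $y$ has a leaf outside $L$, then each $y^{(m)}$ is given by a polynomial simpler than $y$, whose monomials are homogeneous of degree $m$.
\end{enumerate}
\end{Lem}

\begin{proof}
We induct on the depth of the expression. For (2), apply (1) to the monomials of $y$. We obtain $y^{(m)}$ from $y$ by replacing each non-homogeneous monomial by simpler ones, and deleting the homogeneous ones of degree $\neq m$. If nothing were replaced or deleted, then $m=0$ because one end is $1$, and all leaves would lie in $L$.

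For (1), let $y$ be a denominator of $\mu$ with a leaf outside $L$, and let $y_0$ be its lowest non-zero component. By the geometric series, each component of $y^{-1}$ is a finite sum of finite products of $y_0^{-1}$ and components of $y$. By (2), $y_0$ normalizes to a denominator with leaves in $L$ which is simpler than $y$. So each component of $y^{-1}$ is a sum of homogeneous monomials, all of whose denominators are simpler than $y$. Multiplying out the expansions of the factors of $\mu$ gives (1).
\end{proof}

\begin{Prop}
With the diagonal action, $\D\otimes\D$ is a flat $\F G$-module. Thus $H_i(G;\D\otimes\D)=0$ for $i>0$. Moreover, $a\otimes b\mapsto a^*b$ identifies $H_0(G;\D\otimes\D)$ with $\D$.
\end{Prop}

\begin{proof}
Applying $*$ to the first factor turns the action into $g(a\otimes b)=ag^{-1}\otimes gb$. The coinvariants are then $\D\otimes_{\F G}\D$, which equals $\D$ since $\F G$ generates $\D$ as a skew field. For $H\leq G$ and an $\F G$-module $V$, consider the coinvariants
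$$T_H(V)=(\D_H\otimes V\otimes\D_H)_H,\qquad h(a\otimes v\otimes b)=ah^{-1}\otimes hv\otimes hb.$$
It suffices to show that $T_G(V)\to T_G(V')$ is injective whenever $V$ is a submodule of a free module $V'$. We make two observations.

(a) {\it The map $T_H(V')\to T_G(V')$ is injective.} We may take $V'=\F G$. Then $T_G(V')=\D\otimes\D$, and $T_H(V')$ is the direct sum over the cosets $Hg$ of the subspaces $\D_Hg\otimes g^{-1}\D_H$. These are independent by (D1).

(b) Let $\phi:H\to\Z$ be onto, with kernel $L$ and $\phi(t)=1$, and let $R=\bigoplus_m\D_Lt^m$. Then $Q=(R\otimes V\otimes R)_H$ is a graded $R$-bimodule under the outer multiplications. Its part of degree $m$ is $T_L(V)t^m$, since the corresponding part of $R\otimes V\otimes R$ is induced from $L$. Expanding the two outer factors of $\xi\in T_H(V)$ gives a Laurent series $c(\xi)=\sum\xi^{(m)}t^m$, with $\xi^{(m)}\in T_L(V)$. The map $c$ is an $R$-bimodule map, natural in $V$, and it sends the image of each $\eta\in Q$ to $\eta$.

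{\it The map $c$ is injective.} Indeed, by the Ore condition there are non-zero $p,q\in R$ such that $p\xi q$ is the image of some $\eta\in Q$. If $c(\xi)=0$, then $\eta=p\,c(\xi)\,q=0$, and so $\xi=0$.

Now let $H$ be any subgroup, and let $\xi=\sum_j\mu_j\otimes v_j\otimes\nu_j$, where $v_j\in V$ and $\mu_j,\nu_j$ are monomials with leaves in $H$. Suppose that $\xi$ vanishes in $T_H(V')$. We show that it vanishes in $T_H(V)$, by induction on $\bigoplus_j\omega^{|\mu_j|\oplus|\nu_j|}$ and for all $H$ at once.

Using the action of $H$, we may assume that each $\mu_j$ has end $1$. Multiplying $\xi$ on the right by an element of $H$, we may assume the same of $\nu_1$. By (a), we may then replace $H$ by the subgroup generated by the leaves. If it is trivial, our map is the inclusion $V\subset V'$. Otherwise, choose $\phi:H\to\Z$ onto.

By Lemma 2.1, each $\xi^{(m)}$ is a sum of the same kind with leaves in $L$. It arises from $\xi$ by replacing each term with a non-homogeneous factor by simpler terms, and deleting the homogeneous terms of total degree $\neq m$. If nothing were replaced or deleted, the first term would force $m=0$. All leaves would then lie in $L$, although they generate $H$. So $\xi^{(m)}$ is simpler than $\xi$. It vanishes in $T_L(V')$, and hence in $T_L(V)$ by induction. By (b), $\xi=0$ in $T_H(V)$.
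\end{proof}

We can now prove Theorem 1.2. Take $G=\Gamma$, and write $T=\D\otimes\D$. In characteristic two no orientation is needed for Poincar\'e duality, so Proposition 2.1 gives
$$H^j_c(N;T)=0\quad (j<n),\qquad H^n_c(N;T)=\D.$$
The {\it self-intersection} of a middle dimensional homology class is the cup square of its dual, viewed in $H^n_c(N;T)$. Both parts of the theorem follow from the next lemma, by induction on $e$.

\begin{Lem}
Let $2e\leq n$, and assume $H^j_c(N;\D)=0$ for $j<e$. If $\alpha\in H^e_c(N;\D)$ satisfies $\alpha\cup\alpha=0$ in $H^{2e}_c(N;T)$, then $\alpha=0$.
\end{Lem}

\begin{proof}
Let $\tau$ exchange the factors of $T$, and put $S=1+\tau$, so that $S^2=0$. The map $x\mapsto x\otimes x$ induces an isomorphism of $\F G$-modules $\D\cong\ker S/\operatorname{im}S$, as one sees by choosing an $\F$-basis. Let $\rho:\ker S\to\D$ be the resulting surjection. We work with compactly supported singular cochains, which form an exact functor of the coefficients.

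Represent $\alpha$ by a cocycle, and let $a_i=\alpha\cup_i\alpha\in C_c^{2e-i}(N;T)$ be Steenrod's products \cite{St}. They are given by natural formulas in the faces of a simplex, so they make sense with local coefficients and compact supports. They satisfy $a_0=\alpha\cup\alpha$, $\delta a_i=Sa_{i-1}$, $a_e(\sigma)=\alpha(\sigma)\otimes\alpha(\sigma)$, and $a_i=0$ for $i>e$.

Starting from $b_{-1}=0$, we choose cochains $b_i\in C_c^{2e-i-1}(N;T)$ with
$$\delta b_i=a_i+Sb_{i-1}\qquad(0\leq i\leq 2e).$$
For $i=0$ this is possible by hypothesis. For $i>0$ the right side is a cocycle of degree $<n$, and hence a coboundary. Note that $b_{2e}=0$.

We now arrange that $Sb_e=0$, by descending induction from $i=2e$. Suppose $Sb_i=0$ with $i>e$. As $\delta b_i=Sb_{i-1}$, the cochain $\rho b_i$ is a cocycle. It has degree $<e$, so it is a coboundary. Hence $b_i=\delta c+Sc'$ for some cochains $c,c'$, and $Sb_{i-1}=S\delta c'$. Replacing $b_{i-1}$ by $b_{i-1}+\delta c'$ gives $Sb_{i-1}=0$, and preserves the equations with index $\leq i-1$.

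Finally, applying $\rho$ to $\delta b_e=a_e+Sb_{e-1}$ gives $\delta(\rho b_e)=\alpha$.
\end{proof}

We will use Theorem 1.2 in the following form.

\begin{Cor}
Let $M$ be a closed aspherical $2k$-manifold with fundamental group $\pi\leq G$.
\begin{enumerate}
\item $H_i(M;\D)=0$ for $i\neq k$, and so $(-1)^k\chi(M)=\dim_\D H_k(M;\D)$.
\item Suppose $\chi(M)=0$. Let $U\subset M$ be open and connected, and let $\Gamma$ be the image of $\pi_1(U)$ in $\pi$. Then $H_d(U;\D)\to H_d(\Gamma;\D)$ is zero for all $d\geq k$.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) follows from Theorem 1.2(1) and duality. For (2), it suffices to use coefficients in $\D_\Gamma$. The set $U$ lifts to an open subset of $N=\tilde M/\Gamma$, and for $d>k$ we apply Theorem 1.2(1) to $N$.

For $d=k$, let $\alpha\in H^k_c(U;\D_\Gamma)$. By Proposition 2.1, $\alpha\cup\alpha$ lies in
$$H^{2k}_c(U;\D_\Gamma\otimes\D_\Gamma)=H^{2k}_c(N;\D_\Gamma\otimes\D_\Gamma)=\D_\Gamma,$$
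and this group injects into $H^{2k}(M;\D_\pi\otimes\D_\pi)=\D_\pi$. Since $H^k(M;\D_\pi)=0$ by (1), we get $\alpha\cup\alpha=0$. By Theorem 1.2(2), $\alpha$ vanishes in $H^k_c(N;\D_\Gamma)$.
\end{proof}

\section{Hyperplanes and abelian covers.}

By Agol's theorem \cite{A}, a cubulated hyperbolic group has a finite index subgroup $G=\pi_1(X)$, where $X$ is a compact special cube complex. We fix such an $X$ and recall the following facts from \cite{HW}. The hyperplanes of $X$ are embedded and two-sided, and finite covers of $X$ are special. There is a local isometry from $X$ to the Salvetti complex of the right-angled Artin group with one generator for each hyperplane, two generators commuting when the hyperplanes cross. Quasiconvex subgroups of $G$, such as hyperplane stabilizers, are separable. Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}, so $G$ is bi-orderable and Section 2 applies.

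A co-oriented hyperplane $A$ defines a map $f_A:X\to\R/\Z$. On the cubes meeting $A$ it is the coordinate transverse to $A$, and elsewhere it is $0$. The set $\{f_A\neq0\}\cong A\times(0,1)$ is the {\it open carrier} of $A$. The integer combinations of the induced homomorphisms $G\to\Z$ will be called {\it wall characters}. They restrict to wall characters in finite covers.

The next lemma is where negative curvature enters the argument.

\begin{Lem}
There is a finite cover of $X$ in which, as in all further finite covers, every component of the union of the open carriers of two hyperplanes is $\pi_1$-injective.
\end{Lem}

\begin{proof}
The space $\tilde X$ is CAT(0) and hyperbolic, so there is a constant $C$ with the following property. Let $W$ be closed and convex, let $x$ be the projection to $W$ of a point $o$, and let $p\in W$. Then the point of $[o,p]$ at distance $d(o,W)$ from $o$ lies within $C$ of $x$. By convexity, all later points of $[o,p]$ lie within $C$ of $W$.

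For a hyperplane $W\subset\tilde X$, the elements $g$ with $d(W,gW)\leq 4C$ form finitely many double cosets of its stabilizer. By separability, there is a finite regular cover in which distinct lifts to $\tilde X$ of any one hyperplane are more than $4C$ apart. This persists in further covers.

Take two hyperplanes of such a cover, and consider the open carriers of all their lifts. These sets and their non-empty pairwise intersections are contractible, and no three of them meet. Their union is therefore homotopy equivalent to the bipartite graph recording which lifts cross. It suffices to show that this graph is a forest.

Suppose it has an embedded cycle. Fix a point $o$, let $W$ be a hyperplane of the cycle farthest from $o$, and let $x$ be the projection of $o$ to $W$. Let $W'$ be a neighbor of $W$ in the cycle, and $p\in W\cap W'$. Since $d(o,W')\leq d(o,W)$, the point of $[o,p]$ at distance $d(o,W)$ from $o$ is within $C$ of both $x$ and $W'$. So both neighbors of $W$ pass within $2C$ of $x$. They are distinct lifts of the same hyperplane, which is a contradiction.
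\end{proof}

From now on we replace $X$ by this cover. Put $G_0=G$, and let $G_{i+1}\leq G_i$ be the subgroup on which all wall characters of $G_i$ are even. The $G_i$ are normal of finite index in $G$. Let $X_i$ be the corresponding covers.

\begin{Lem}
The intersection of the $G_i$ is trivial.
\end{Lem}

\begin{proof}
Let $g\neq1$, and let $\gamma$ be a shortest edge path in $\tilde X$ from a vertex $x$ to $gx$. Suppose $g\in G_{i+1}$. We show that $\gamma$ meets more hyperplanes of $X_{i+1}$ than of $X_i$. As $\gamma$ has finite length, this can happen only for finitely many $i$.

In $X_i$, the path $\gamma$ crosses each hyperplane an even number of times. Choose two edges $e,e'$ of $\gamma$ which are dual to a common hyperplane $A$ of $X_i$, and are as close along $\gamma$ as possible. Let $\beta$ be the subpath joining their endpoints on the negative side of $A$. If $e,e'$ cross $A$ in the same direction, then $\beta$ crosses $A$ exactly once. If they cross in opposite directions, then some edge between them is dual to a hyperplane disjoint from $A$, because $\gamma$ spells a reduced word in the Artin group of $X_i$. By the choice of $e,e'$, this hyperplane is crossed exactly once by $\beta$.

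If $e,e'$ were dual to the same hyperplane of $X_{i+1}$, we could close $\beta$ to a loop in $X_{i+1}$ by a path along that hyperplane. In $X_i$, this extra path meets only hyperplanes transverse to $A$. The loop would cross some hyperplane of $X_i$ an odd number of times, contrary to the definition of $G_{i+1}$.
\end{proof}

For $\phi:H\to\Z$, the {\it Novikov ring} $\Nov(H,\phi)$ consists of the formal $\F$-linear combinations of elements of $H$ with finitely many terms in each set $\{\phi\leq c\}$.

\begin{Lem}
Let $N\leq G_{i_0}$ be of type $FP_\infty$ over $\F$, with $H_*(N;\D)=0$. Put $N_i=N\cap G_i$. Then there are $j\geq i_0$ and a wall character $\phi$ of $G_j$ such that $H_*(N_j;\Nov(N_j,\pm\phi))=0$ for both signs.
\end{Lem}

\begin{proof}
Take a resolution of $\F$ by finitely generated free $\F N$-modules. After tensoring with $\D_N$ it has a chain contraction. Since subgroups of $G$ have no homology above degree $\dim X$, only finitely many entries of the contraction matter. Write them as polynomials with leaves in $N$.

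For $j\geq i\geq i_0$, right multiplication on $\F N_i=\bigoplus_{a=1}^d\F N_jg_a$ defines a homomorphism $\F N_i\to\Mat_d(\F N_j)$. Call a finite set $E$ of denominators with leaves in $N_i$ {\it $i$-good} if, for some $j\geq i$ and some wall character $\phi$ of $G_j$, its members can be evaluated and are invertible in both rings $\Mat_d(\Nov(N_j,\pm\phi))$.

It suffices to show that every such $E$ is $i$-good. Indeed, each Novikov ring lies in a skew field of Laurent series containing $\D_{N_j}$. By uniqueness of inverses, evaluation over the Novikov ring agrees with evaluation over $\D_{N_j}$. So our contraction, written over $N_j$, will have its entries in the Novikov ring.

We always add to $E$ the denominators nested in its members, and discard those whose leaves are all trivial (their value is $1$). If $E\neq\emptyset$, we apply one of two moves.

\vskip 5pt
\noindent{\it Move A: all leaves lie in $N_{i+1}$.} Over $N_{i+1}$, a member of $E$ becomes a diagonal matrix of conjugates of itself. Let $E'$ be the finite set of these conjugates. If $E'$ is $(i+1)$-good, then $E$ is $i$-good.

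\vskip 5pt
\noindent{\it Move B: some leaf lies outside $N_{i+1}$.} Choose a wall character $\phi_0$ of $G_i$ which is non-zero on this leaf, and let $L=N_i\cap\ker\phi_0$. Replace each $y\in E$ having a leaf outside $L$ by its normalized lowest components with respect to $\phi_0$ and to $-\phi_0$. By Lemma 2.1 these are simpler than $y$, and the resulting set $E'$ has all its leaves in $L$.

Suppose $E'$ is $i$-good, by means of $j$ and $\phi'$. We claim that $\phi=q\phi_0+\phi'$ works for $E$ when the integer $q$ is large. We treat the plus sign, as the other is symmetric.

To the matrix with the single entry $h\in N_j$ in position $(a,b)$, assign the two degrees $\deg_0=\phi_0(g_a^{-1}hg_b)$ and $\deg'=\phi'(h)$. Let $\mathcal R$ be the ring of formal sums of such matrices on whose support $\deg_0$ is bounded below, and $q\deg_0+\deg'$ has finite sublevel sets for all large $q$. Let $\mathcal S\supset\D_{N_j}$ be the skew field of series in (D2) for the lexicographic order defined by $(\phi_0,\phi')$. Then $\mathcal R\subset\Mat_d(\mathcal S)$.

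Right multiplication on $\D_{N_i}=\bigoplus\D_{N_j}g_a$ also embeds $\D_{N_i}$ in $\Mat_d(\mathcal S)$. By (D2) for $L\cap N_j\lhd L$, it takes $\D_Lg$ to matrices with $\deg_0=\phi_0(g)$. It can therefore be computed term by term on $\phi_0$-expansions, since a homomorphism on $\D_{N_i}$ is determined by its restriction to $\F N_i$.

The members of $E'$ and their inverses lie in the part of $\Mat_d(\Nov(N_j,\phi'))$ with $\deg_0=0$, which is a subring of $\mathcal R$. Now let $y\in E$ have a leaf outside $L$. Assume inductively that the denominators nested in $y$ are units of $\mathcal R$, so that $y\in\mathcal R$. Its lowest component $y_0$ is a unit of $\mathcal R$, and $y_0^{-1}y=1+z$, where $z\in\mathcal R$ has $\deg_0\geq1$ on its support. For large $q$ we have $q\deg_0+\deg'\geq1$ on this support, so $\sum_l z^l$ converges in $\mathcal R$. Hence $y$ is a unit of $\mathcal R$. As $E$ is finite, one value of $q$ serves for all its members, which proves the claim.

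\vskip 5pt
It remains to see that the moves lead to $E=\emptyset$. Suppose not. The largest complexity occurring in $E$ never increases, so it is eventually constant. From then on, the members attaining it are conjugates of finitely many fixed denominators, each with a non-trivial leaf. The $N_i$ are normal in $N$ and have trivial intersection, so Move A occurs only finitely often. But Move B decreases the ordinal $\bigoplus_{y\in E}\omega^{|y|}$, and cannot be repeated forever.
\end{proof}

We also need two known results about an epimorphism $\phi:N\to\Z$ with kernel $N'$, where $N$ is of type $FP_\infty$ over $\F$. If $H_*(N;\Nov(N,\pm\phi))=0$, then $N'$ is of type $FP_\infty$ over $\F$; this is Sikorav's theorem in the form of \cite[Theorem 5.3]{F}. In that case $H^{i+1}(N;\F N)\cong H^i(N';\F N')$ for all $i$, by \cite[Theorem D]{FIK}.

\begin{Prop}
Let $\pi\leq G$ be the fundamental group of a closed aspherical $n$-manifold. Let $K_j$ be the subgroup of $\pi\cap G_j$ on which all wall characters of $G_j$ vanish. Then $H_*(K_j;\D)\neq0$ for some $j$.
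\end{Prop}

\begin{proof}
Suppose not. For $0\leq r\leq n$ we construct a group $N$ which is the common kernel in $\pi\cap G_i$ of some wall characters of some $G_i$, is of type $FP_\infty$ over $\F$, and has $H^{n-r}(N;\F N)\neq0$. For $r=0$, take $N=\pi$.

Any such $N$ contains $K_i$ as a normal subgroup, so $H_*(N;\D)=0$ by the Hochschild-Serre spectral sequence. Apply Lemma 3.3. The character $\phi$ is non-zero on $N_j$, since $H_0(N_j;\F N_j)\neq0$. Passing to a finite index subgroup does not change cohomology with group ring coefficients. So by the two results just quoted, $N_j\cap\ker\phi$ serves for $r+1$.

For $r=n$ we get $H^0(N;\F N)\neq0$. Then $N$ is finite, and hence trivial. This contradicts $H_0(N;\D)=0$.
\end{proof}

\section{The Hopf inequality and applications.}

We now prove Theorem 1.1. Put $n=2k$. We may pass to finite covers of $M$, so we assume $\pi=\pi_1(M)\leq G=\pi_1(X)$, with $X$ as in Section 3. By Corollary 2.1(1), it suffices to derive a contradiction from $\chi(M)=0$. Under this assumption, $M$ and all its finite covers have zero homology with coefficients in $\D$.

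Replace $G$ by the group $G_j$ of Proposition 3.1, and $M,X$ by the corresponding covers. Choose a map $h:M\to X$ inducing the inclusion of $\pi$. For a set $I$ of hyperplanes of $X$, let $f_I:M\to T^I$ have coordinates $f_A\circ h$ for $A\in I$. Let $M_I\to M$ be the pullback of the covering $\R^I\to T^I$. It may be disconnected, and it has a proper map $\tilde f_I:M_I\to\R^I$.

We have $H_*(M_\emptyset;\D)=0$, while $H_*(M_I;\D)\neq0$ when $I$ is the set of all hyperplanes. Fix a {\it minimal} $I$ with $H_*(M_I;\D)\neq0$. Number its members $1,\ldots,r$, and write $f=f_I$. Let $u$ be the generator of $H^r_c(\R^r;\F)$.

\vskip 5pt
\noindent{\bf Claim 1:} For every $i$, the map $y\mapsto(\tilde f^*u\cup y)\cap[M_I]$ is an isomorphism $H^i(M_I;\D)\to H_{n-r-i}(M_I;\D)$.

\begin{proof}
Let $C_*$ be the $\F\pi$-chain complex of the universal cover of a finite complex homotopy equivalent to $M$. Let $\phi_1,\ldots,\phi_r$ be the characters of the hyperplanes in $I$, and let $t_1,\ldots,t_r$ be central variables.

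Fix $a\in I$, and map $\pi$ into $\Lambda=\D[t_b^{\pm1}:b\neq a]$ by $g\mapsto g\prod_{b\neq a}t_b^{\phi_b(g)}$. By (D3), the complex $\Lambda\otimes_{\F\pi}C_*$ computes $H_*(M_{I-\{a\}};\D)$, which is zero by minimality. It is a finite free complex, so it is contractible.

Expansion with respect to $\phi_a$ gives a ring homomorphism
$$\D\to\D((t_a)),\qquad x\mapsto\sum_m x^{(m)}t_a^m,$$
which takes $g$ to $gt_a^{\phi_a(g)}$. Apply it to the contraction. We find that $H^*(M;W)=0$ for every module $W$ over $\D((t_a))[t_b^{\pm1}:b\neq a]$, where $g\in\pi$ acts as $g\prod_{b\in I}t_b^{\phi_b(g)}$. Using $-\phi_a$, the same holds with $\D((t_a^{-1}))$ in place of $\D((t_a))$.

Let $W_a$ be the module of series $\sum_{z\in\Z^r}x_zt^z$, with $x_z\in\D$, on whose support $z_1,\ldots,z_a$ are bounded. Let $W_a^\pm\subset W_{a-1}$ consist of the series on whose support $\pm z_a$ is bounded below. By the previous paragraph, the middle term of the exact sequence
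$$0\to W_a\to W_a^+\oplus W_a^-\to W_{a-1}\to0$$
has no cohomology. The connecting maps therefore give an isomorphism
$$H^i(M_I;\D)=H^i(M;W_0)\cong H^{i+r}(M;W_r)=H^{i+r}_c(M_I;\D).$$
The $a$-th connecting map cuts a cocycle off along the half-space $z_a\geq0$ and takes the coboundary. It is thus the cup product with the class dual to the $a$-th coordinate hyperplane, and the product of these $r$ classes is $\tilde f^*u$. Poincar\'e duality on $M_I$ completes the proof.
\end{proof}

Let $E=(M_I\times\R^r)/\Z^r$. This is a covering space of $M\times T^r$, and a bundle over $T^r$ with fiber $M_I$. We give it the local system $\D$ pulled back from $M$. The graph of $\tilde f$ defines a map $\sigma:M\to E$ lying over $(\mathrm{id},f)$. For an open set $B\subset T^r$, let $E_B$ be the part of $E$ over $B$, and let $U_B=f^{-1}(B)\subset M$.

\vskip 5pt
\noindent{\bf Claim 2:} For every open $B\subset T^r$, the map $\sigma_*:H_*(U_B;\D)\to H_*(E_B;\D)$ is surjective.

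\begin{proof}
Let $\mathcal H^i(B)$ be the direct limit of the groups $H^i(E_B,E_{B-C};\D)$ over compact sets $C\subset B$. Since $U_B\to B$ is proper, we have a composite
$$\mathcal H^i(B)\xrightarrow{\ \sigma^*\ }H^i_c(U_B;\D)\cong H_{n-i}(U_B;\D)\xrightarrow{\ \sigma_*\ }H_{n-i}(E_B;\D).$$
It suffices to show that it is an isomorphism. If $B$ is a small convex set, then $E_B\cong M_I\times B$ and $\mathcal H^i(B)\cong H^{i-r}(M_I;\D)$, and the composite is the map of Claim 1. All four terms have Mayer-Vietoris sequences in $B$, compatible with the three maps, and they commute with increasing unions. As in the usual proof of Poincar\'e duality, the five lemma gives the result for finite unions of small convex sets, and passing to the limit gives it for all $B$.
\end{proof}

Now put $s=\lfloor r/2\rfloor$, and fix the open set
$$B=(T^2-\{0\})^s\times(T^1-\{0\})^{r-2s}\subset T^r.$$

\vskip 5pt
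\noindent{\bf Claim 3:} $H_d(E_B;\D)\neq0$ for some $d\geq k$.

\begin{proof}
Let $l$ be the largest degree for which $V=H_l(M_I;\D)$ is non-zero. Then $H^l(M_I;\D)\neq0$, so Claim 1 gives non-zero homology in degree $n-r-l$. Hence $2l\geq 2k-r$, which implies $l+s\geq k$.

The set $B$ is homotopy equivalent to $Y^s$, where $Y$ is a figure eight. The top corner of the spectral sequence of $E_B\to B$ gives
$$H_{l+s}(E_B;\D)=H_s(Y^s;V),$$
and $\pi_1(Y^s)$ acts on $V$ through $\Z^{2s}$.

For a non-zero $\F[\Z^2]$-module $V'$, with generators of $\Z^2$ acting by $a$ and $b$, the group $H_1(Y;V')$ is the kernel of $(v,w)\mapsto(a-1)v+(b-1)w$. It contains all the pairs $((b-1)v,(a-1)v)$. If these pairs are all zero, it is the whole of $V'\oplus V'$. In either case $H_1(Y;V')\neq0$. Since $H_s(Y^s;V)=H_1(Y;H_{s-1}(Y^{s-1};V))$, induction on $s$ gives $H_s(Y^s;V)\neq0$.
\end{proof}

By Claims 2 and 3, there is a component $U$ of $U_B$ for which $H_d(U;\D)\to H_d(E_B;\D)$ is non-zero. Let $\Gamma$ be the image of $\pi_1(U)$ in $\pi$.

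\vskip 5pt
\noindent{\bf Claim 4:} This map factors through $H_d(U;\D)\to H_d(\Gamma;\D)$.

\begin{proof}
The space $E_B$ covers $M\times B$. Its components are thus aspherical, and their fundamental groups inject into $\pi\times\pi_1(B)$. So it suffices to show that if a loop $\gamma$ in $U$ is null-homotopic in $M$, then $f\gamma$ is null-homotopic in $B$.

Consider a factor $T^2-\{0\}$ of $B$, corresponding to hyperplanes $A,A'$. Its preimage in $X$ under $(f_A,f_{A'})$ is the union of the open carriers of $A$ and $A'$. The loop $h\gamma$ lies in this union and is null-homotopic in $X$. By Lemma 3.1 it is null-homotopic in the union, so its image in $T^2-\{0\}$ is null-homotopic. The remaining factor of $B$, if present, is contractible.
\end{proof}

Thus $H_d(U;\D)\to H_d(\Gamma;\D)$ is non-zero for some $d\geq k$. This contradicts Corollary 2.1(2), and Theorem 1.1 is proved.

\vskip 5pt

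We turn to Corollary 1.1, which uses the doubling argument indicated in \cite{L}. Quasiconvex subgroups of cubulated hyperbolic groups are cubulated \cite{Ha}. So for odd $n$, Theorem 1.1 applies to the components of $\partial M$, and we conclude from $\chi(M)=\chi(\partial M)/2$.

For even $n$, the double $DM$ is a closed manifold which is locally CAT($-1$) after rescaling. Its fundamental group is hyperbolic, and it splits as a finite graph of virtually compact special groups with quasiconvex edge groups. Such a group is virtually compact special, by Wise's quasiconvex hierarchy theorem \cite{W} (see also \cite[Theorem 10.2]{A}). We apply Theorem 1.1 to a finite cover of $DM$ and use $\chi(DM)=2\chi(M)$.

For a P-manifold $P$, the chambers $P_i$ have quasiconvex fundamental groups, so the above applies to them. Suppose $m_Z\geq3$ boundary components are glued along the component $Z$ of the branching locus. Then $\chi(P)=\sum_i\chi(P_i)-\sum_Z(m_Z-1)\chi(Z)$. This equals $\sum_i\chi(P_i)$ for even $n$, and $-\sum_Z(m_Z/2-1)\chi(Z)$ for odd $n$. In both cases every term has the required strict sign, which gives Corollary 1.1.

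For Corollary 1.2, we may assume that $k\geq1$ and, after passing to a finite cover, that $\pi\leq G$. Then $\pi$ is a subgroup of a right-angled Artin group and has a finite classifying space. For such groups, Fisher \cite[Theorems A, B and Corollary C]{F} shows that vanishing of $H_i(\pi;\D_\pi)$ for $i\leq m$ implies vanishing of $b_i^{(2)}(\pi)$ for $i\leq m$. Corollary 2.1(1) and Poincar\'e duality therefore give $b_i^{(2)}(\tilde M)=0$ for $i\neq k$. Hence $b_k^{(2)}(\tilde M)=(-1)^k\chi(M)$, which is positive by Theorem 1.1.

Finally, consider Corollary 1.3. A bundle over the circle has zero Euler characteristic, so by Theorem 1.1 the dimension of $M$ is odd. Each component of $F$ is homotopy equivalent to a cover of $M$. It is thus aspherical, with fundamental group contained in $\pi_1(M)$, and Theorem 1.1 gives $(-1)^k\chi(F)>0$. If $M$ were a bundle over $T^2$, it would be a bundle over the circle whose fiber $F$ is again a bundle over the circle. This would force $\chi(F)=0$, which we have just excluded.

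\end{document}
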